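# Sharp thresholds between extinction and propagation in every dimension, without symmetry or compact support

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transition between extinction and propagation for $u_t=\Delta u+f(t,u)$ on $\mathbb R^N$ is sharp for every $N$. The reaction may be autonomous or time-periodic, and of ignition, bistable or degenerate monostable type, subject to mild conditions near its zeros. The data need only vanish at infinity. In the monostable case their tails must also be separated, and this cannot be omitted. Nothing is assumed about ground states. The proof uses a change of variables of Ding and Matano to construct a subsolution of the linearized equation.

## 1. Introduction

Consider
$$u_t=\Delta u+f(t,u),\qquad x\in\mathbb R^N,\ t>0,\qquad f(t,0)=f(t,1)=0. \tag{1}$$
A *datum* is a measurable function $u_0:\mathbb R^N\to[0,1]$. A solution *goes extinct* if $u\to0$ uniformly as $t\to\infty$, and *propagates* if $u\to1$ locally uniformly. The threshold problem goes back to Kanel' [K]: along an increasing family of data, does a single parameter separate these two behaviours?

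### Known results

* **One dimension, autonomous reaction.** Zlatoš [Zl] proved sharpness for characteristic functions of intervals, and Du and Matano [DuM] for compactly supported data. For ignition reactions they assume that $f$ is nondecreasing near the ignition temperature. Matano and Poláčik [MP] treated bistable reactions with data in $C_0(\mathbb R)$.
* **All dimensions, compact support.** Poláčik [P] proved sharpness for a class of nonautonomous reactions with $\sup_t f_u(t,0)<0$. This excludes ignition and monostable reactions.
* **All dimensions, radial data.** Muratov and Zhong [MZ] treated autonomous reactions and radially nonincreasing $L^2$ data. For bistable reactions, and for ignition reactions with $N\ge3$, they assume that the set of radial ground states is totally disconnected. In the latter case they also impose a condition on steady states tending to the ignition temperature. They ask whether sharpness persists when there is a continuum of ground states. They also record the case of nonsymmetric, slowly decaying data as open.
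* **Recent related work.** Restrepo [R] treats $H^1$ data for a class of subcritical reactions with a unique nondegenerate ground state. Quittner and Souplet [QS] study thresholds for superlinear blow-up problems. Zhou [Zh] treats radial data for the porous medium equation with combustion. See [ADHR] for a recent account of the subject.

To my knowledge, sharpness was open for ignition reactions with nonradial data when $N\ge2$, even under compact support. For $N\ge2$ and general data in $C_0$, it was open even for $f(u)=u(1-u)(u-\theta)$.

### Hypotheses

We work in either of two settings.

* **(Aut)** $f=f(u)$ is Lipschitz on $[0,1]$. Put $g=f$.
* **(Per)** $f$ is $1$-periodic in $t$, and $\partial_u^jf$ is continuous on $\mathbb R\times[0,1]$ for $0\le j\le3$. Let $h(t;a)$ solve $h_t=f(t,h)$, $h(0;a)=a$, and put $g(a)=h(1;a)-a$.

Other periods reduce to $1$ by scaling. We assume that $g>0$ on $(\theta,1)$ for some $\theta\in[0,1)$, and that one of the following holds.

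* **Ignition:** $\theta>0$ and $g=0$ on $[0,\theta]$.
* **Bistable:** $\theta>0$ and $g<0$ on $(0,\theta)$. Moreover, $g$ is nonincreasing near $0$ and nondecreasing in a left neighbourhood of $\theta$.
* **Monostable:** $\theta=0$.

We use two further conditions.

**(H)** If $\theta>0$, then $g'(a)/g(a)\to+\infty$ as $a\downarrow\theta$. If $\theta=0$, then $\liminf_{a\downarrow0}ag'(a)/g(a)>1$. Limits are taken along points of differentiability.

**(I)** For some $a_*<1$ and $R_*<\infty$, the solution with datum $a_*\mathbf 1_{B_{R_*}}$ propagates.

Since $\log g(a)\to-\infty$ as $a\downarrow\theta$, we always have $\limsup g'/g=+\infty$. So for $\theta>0$, condition (H) only forbids oscillation of $g'/g$. It holds, for example, if $g$ is convex or real-analytic on some $[\theta,\theta+\delta]$. For $\theta=0$ it covers $u^p(1-u)$ with $p>1$ and the Arrhenius law $e^{-A/u}(1-u)$.

Condition (I) says that propagation is possible. It is automatic in the ignition and monostable cases (Lemma 4). For autonomous bistable $f$, it holds when $\int_0^1f>0$ [AW].

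In (Per), the sign conditions concern only the period map, so $f$ itself may change sign in time.

### Results

Let $X$ be the set of data with $\int_{B_1(x)}u_0\to0$ as $|x|\to\infty$. It contains all data in $C_0$ or in $L^p$, $p<\infty$. We write $u,\tilde u$ for the solutions with data $u_0,\tilde u_0$, and identify data that agree almost everywhere.

**Theorem 1.** *Let $N\ge1$ and assume (H) and (I). Let $u_0\le\tilde u_0$ be distinct data with $u_0\in X$. If $\theta=0$, assume also that*
$$\tilde u_0\ge(1+\eta)u_0\quad\text{outside a bounded set, for some }\eta>0. \tag{2}$$
*Then $u$ goes extinct or $\tilde u$ propagates.*

Condition (2) holds if $u_0$ has compact support, and also along rays $\lambda\phi$. It cannot be omitted. If $N\ge11$ and $f(u)=u^p$ near $0$ with $p$ large, there are strictly ordered, arbitrarily small positive steady states in $C_0$; see [GNW].

For Kanel's original problem, the hypothesis used in one dimension suffices.

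**Theorem 2.** *Let $f$ be an autonomous Lipschitz ignition reaction that is nondecreasing on some $[\theta,\theta+\delta]$. If $u_0$ has compact support, Theorem 1 holds without (H).*

**Corollary 3 (sharp threshold).** *Let $(\phi_\lambda)_{0\le\lambda\le1}$ be data such that every pair $\phi_\lambda,\phi_\mu$ with $\lambda<\mu$ satisfies the hypotheses of Theorem 1 or Theorem 2. Suppose that, for some $p\in[1,\infty]$, $\|\phi_\mu-\phi_\lambda\|_{L^p}\to0$ whenever $\mu\to\lambda$. Suppose that $\phi_0$ leads to extinction and $\phi_1$ to propagation.*

*Then there is $\lambda^*\in[0,1)$ with extinction for all $\lambda<\lambda^*$ and propagation for all $\lambda>\lambda^*$. If $\theta>0$, then $\lambda^*>0$ and neither behaviour occurs at $\lambda^*$.*

For the reactions above, this removes radial symmetry, compact support, linear stability of $0$, and all assumptions on steady states. In particular, it answers the question of Muratov and Zhong for these reactions. The time-periodic ignition case is new even for $N=1$; compare [DiM, Remark 1.8].

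We do not identify the limit of the threshold solution. Some of the earlier theorems, within their classes of data, require less of $f$ near its zeros, and [P] allows nonperiodic time dependence.

### Method

Ding and Matano [DiM] studied convergence in one dimension. Their key device is to write $u=h(t;v)$, which replaces the reaction by a quadratic gradient term, and then to control that term by an exponential substitution. We apply this device to the *linearized* equation. It yields a convex function $\Psi(t,u)$ that is a subsolution up to a level $b$ slightly above $\theta$.

Above $b$ we use $|\nabla u|$. It is always a subsolution, and it is strict where the direction of $\nabla u$ varies. If $u$ does not propagate, that direction must vary near every point above level $b$. Combining the two subsolutions forces positive perturbations of $u$ to grow unless $u$ goes extinct.

Using spatial derivatives to detect instability is a classical idea; see [SZ] and [P]. Theorem 2 also uses the scaling argument of [Zl].

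## 2. The flow coordinate

### Conventions

Let $L$ be a Lipschitz constant of $f$ in $u$. Solutions take values in $[0,1]$ and lie in $W^{2,1}_{p,\rm loc}$ for all finite $p$. On $\{t\ge1/2\}$, both $u$ and $\nabla u$ are bounded and Hölder continuous, uniformly over all data. Let $M$ bound $|\nabla u|$ there.

Differential inequalities hold in distributions. We use the comparison principle for $\partial_t-\Delta-c(x,t)$, with $c\in L^\infty$, among functions bounded on finite time strips. If $u_0\in X$, then $e^{t\Delta}u_0\in C_0$ for $t>0$, and $\|e^{t\Delta}u_0\|_\infty\to0$ as $t\to\infty$.

In (Aut), define $f'$ at a point of nondifferentiability as its upper limit along points of differentiability. The Lipschitz chain rule holds with this choice, because the derivative of a Sobolev function vanishes almost everywhere on the preimage of a null set.

### The change of variables

In (Per), for $0\le t\le1$ put
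$$J_t(a)=a+tg(a)=(1-t)a+t\,h(1;a).$$
Both $h(t;\cdot)$ and $J_t$ are increasing $C^3$ diffeomorphisms of $[0,1]$, with derivatives bounded below uniformly in $t$. Define $\chi$ and $G$ by
$$\chi(t,h(t;a))=J_t(a),\qquad G(t,J_t(a))=g(a).$$
Then $\chi(0,u)=\chi(1,u)=u$. Extend $\chi$ and $G$ periodically from $0\le t<1$. This is the coordinate of [DiM], interpolated so that it is continuous in time.

In (Aut), take $\chi(t,u)=u$, $J_t=\mathrm{id}$ and $G=f$.

In both settings write
$$v=\chi(t,u),\qquad \rho=1/\chi_u,\qquad m=G_v(t,v),\qquad D=\partial_t+f\,\partial_u .$$
The functions $\rho,1/\rho,\rho_u,\rho_{uu},m$ are bounded. At integer times, $v=u$ and $\rho=1$. If $v=J_t(a)$, then
$$G=g(a),\qquad m=g'(a)/J_t'(a). \tag{3}$$
Since $J_t$ fixes the zeros of $g$, the function $G(t,\cdot)$ has the same zeros and signs as $g$. Also $\inf_tG(t,\cdot)$ is continuous, and positive on $(\theta,1)$.

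For noninteger $t$,
$$D\chi=G,\qquad D\log\rho=f_u-m. \tag{4}$$
In (Aut) this is immediate. In (Per), differentiate $\chi=J_t(a)$ and $\rho=h_a(t;a)/J_t'(a)$ in $t$ at fixed $a$.

We repeatedly use the following identity for a function $\Phi(t,u)$ evaluated along a solution:
$$(\partial_t-\Delta)\Phi=D\Phi-\Phi_{uu}|\nabla u|^2. \tag{5}$$

Call a solution **thin at level $b$, with radius $R$,** if for every $t\ge1$ the set $\{v(\cdot,t)\ge b\}$ contains no ball of radius $R$. Every smaller solution then has the same property.

**Lemma 4.** *The following statements hold without (H).*

1. *If $\theta>0$, $u_0\in X$, and $u(\cdot,n)\le\theta$ for an integer $n\ge1$, then $u$ goes extinct.*
2. *Condition (I) holds in the ignition and monostable cases.*
3. *Under (I), a solution that does not propagate is thin at every level $b\in(\theta,1)$.*

*Proof.* Fix $K$ so large that $e^{K\chi}$ and $e^{-K\chi}$ are convex in $u$.

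(1) Comparison with the spatially constant solution $v\equiv\theta$ gives $v\le\theta$, hence $G\le0$, for $t\ge n$. By (4) and (5), $y=e^{Kv}-1$ satisfies $y_t\le\Delta y$ there. Since $y(\cdot,n)\le Ce^{n\Delta}u_0$, we have $y\to0$ uniformly.

(2) Here $G\ge0$. The function $y=(1-e^{-Kv})/(1-e^{-K})$ satisfies
$$y_t-\Delta y\ge cG(t,v)\ge f_0(y)$$
for some autonomous $C^1$ ignition reaction $f_0$. Aronson and Weinberger [AW] proved that every such $f_0$ satisfies (I). Comparison gives (I) for $f$.

(3) Suppose that $v(\cdot,s)\ge b$ on $B_R(x_0)$. Let $z'=f(t,z)$ with $\chi(s,z(s))=b$. Then $\zeta=\chi(t,z)$ solves $\zeta'=G(t,\zeta)$. Hence there is $T_0$, independent of $s$, such that $z(t)\ge(1+a_*)/2$ for $t\ge s+T_0$. Choose an integer $n\in[s+T_0,s+T_0+1]$. By comparison,
$$z(n)-u(\cdot,n)\le e^{L(n-s)}e^{(n-s)\Delta}\mathbf 1_{\mathbb R^N\setminus B_R(x_0)}.$$
If $R$ is large, independently of $s$ and $x_0$, then $u(\cdot,n)\ge a_*$ on $B_{R_*}(x_0)$. So $u$ propagates. ∎

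## 3. A convex subsolution of the linearized equation

Given $\psi:[0,1]\to\mathbb R$, put $\Psi(t,u)=\rho\,\psi(v)$. By (4) and (5),
$$(\partial_t-\Delta-f_u)\Psi=-E(t,u,|\nabla u|), \tag{6}$$
where
$$E(t,u,\xi)=\rho\,(m\psi-G\psi')+\Psi_{uu}\,\xi^2,\qquad
\Psi_{uu}=\frac{\psi''}{\rho}+\frac{\rho_u}{\rho}\psi'+\rho_{uu}\psi. \tag{7}$$

**Lemma 5.** *Assume (H). There are $b\in(\theta,1)$, $c>0$, and a strictly increasing $\psi\in C^1[0,1]\cap C^{1,1}_{\rm loc}(0,1]$ such that*
$$E(t,u,\xi)\ge c\,(m_++\xi^2)(\xi+\Psi_+)\qquad\text{for }0<v<b,\quad 0\le\xi\le M. \tag{8}$$
*If $\theta>0$, then $\psi$ vanishes at a point $a_0\in(0,\theta)$. If $\theta=0$, then $\psi(0)=0$. In the ignition case, the same holds with $b=\theta$ without (H).*

*Proof.* **Case $\theta>0$.** For $a_0\in(0,\theta/2)$ and $K\ge1/a_0$, let
$$\psi(v)=e^{(v-a_0)/a_0}+e^{K(v-a_0)}-2.$$
Since $\psi+2\ge e^{-1}$, we have
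$$|\psi|\le7(\psi+2)\le7a_0\psi',\qquad \psi'\le a_0\psi''.$$
By (7), if $a_0$ is small, independently of $K$, then $\Psi_{uu}$ is bounded below by a positive constant. By (3), we may fix $a_0$ so small that also $m\le0$ for $v\le a_0$, and $m\ge0$ for $\theta-a_0\le v\le\theta$.

We claim that $K$ and $b$ can be chosen so that
$$m\psi-G\psi'\ge c\,m_+\qquad(0<v<b). \tag{9}$$

* On $(0,a_0]$, each of $m,\psi,G$ is nonpositive, so (9) holds.
* On $[a_0,\theta-a_0]$, we have $m=G=0$ in the ignition case. In the bistable case, $G\le-c_1<0$ and $|m|\le C_1$, with constants independent of $K$. Here $\psi\ge0$ and $\psi'\ge K(\psi+2)/2$. Taking $K\ge2C_1/c_1$ makes the left side of (9) at least $2C_1$. Fix $K$.
* On $[\theta-a_0,\theta]$, we have $G\le0\le m$ and $\psi\ge\psi(\theta-a_0)>0$.
* By (H) and (3), $m/G\to+\infty$ as $v\downarrow\theta$, uniformly in $t$. So if $b$ is close to $\theta$, then $m>0$ and $G\psi'\le m\psi/2$ on $(\theta,b)$. This is the only use of (H).

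Thus $E\ge c(m_++\xi^2)$. Since $\xi+\Psi_+$ is bounded, (8) follows.

**Case $\theta=0$.** By (H), $ag'\ge pg$ near $0$ for some $p>1$. Hence $g(a)=O(a^p)$. Put
$$\psi(v)=v+v^{3/2}+v\int_0^v\frac{g(s)}{s^2}\,ds .$$
Then $\psi'\ge1$, both $\psi/v$ and $\psi'$ tend to $1$ at $0$, and
$$\psi''=\tfrac34v^{-1/2}+g'(v)/v .$$

In (Per) we have $g'(0)=0$. Therefore $m=O(v)$, and $J_t(a)/a$ and $J_t'(a)$ tend to $1$ as $a\to0$, uniformly in $t$. In both settings, (3) now gives $vm\ge p'G>0$ for small $v$, with some $p'>1$. For such $v$,
$$m\psi-G\psi'\ge mv\Big(\frac\psi v-\frac{\psi'}{p'}\Big)\ge c\,mv .$$

Since $\psi''\to\infty$ at $0$, (7) gives, for small $v$,
$$\Psi_{uu}\ge c\psi''\ge c'(1+m/v).$$
The last inequality uses $m=g'(v)$ in (Aut) and $m=O(v)$ in (Per). Hence, for small $b$,
$$E\ge c\,(mv+m\xi^2/v+\xi^2)\ge c'\big(m(v+\xi)+\xi^2\big).$$
As $0\le\Psi\le Cv$ and $\xi\le M$, this gives (8). ∎

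## 4. The gradient of a thin solution must turn

**Lemma 6.** *Let $0<b'<b<1$ and $R>0$. There is $c>0$ with the following property. If $u$ is thin at level $b'$ with radius $R$, $s\ge1$, and $v(x,s+1)\ge b$, then for every unit vector $e$,*
$$\Big[e^{\Delta}\big(|\nabla u(\cdot,s)|-\partial_eu(\cdot,s)\big)\Big](x)\ge c .$$

*Proof.* Otherwise there are $u_k,x_k,s_k,e_k$ for which the left side tends to $0$. Translating in space, and by integers in time, we may assume that $x_k=0$ and $s_k\in[1,2]$. Along a subsequence, $s_k\to s$ and $e_k\to e$. Moreover, $u_k$ and $\nabla u_k$ converge locally uniformly on $\{t\ge1/2\}$ to a solution $U$ and its gradient.

The integrand is nonnegative and the heat kernel is positive. Therefore $|\nabla U(\cdot,s)|=\partial_eU(\cdot,s)$ everywhere; that is, $\nabla U=|\nabla U|e$ at time $s$. It follows that
$$U(\cdot+z,s)\ge U(\cdot,s)\qquad\text{whenever }z\cdot e\ge0 .$$
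By comparison, the same holds at time $s+1$. Hence $\chi(s+1,U(z,s+1))\ge b$ on the half-space $\{z\cdot e\ge0\}$.

Fix a closed ball of radius $R$ in this half-space. For large $k$, we have $v_k(\cdot,s_k+1)>b'$ on that ball. This contradicts thinness. ∎

## 5. The main estimate

**Proposition 7.** *Let $u_0\le\tilde u_0$ be distinct data in $X$, and put $w_0=\tilde u_0-u_0$. If $\theta=0$, suppose that $\tilde u_0\le Cw_0+\mathbf 1_B$ for some constant $C$ and ball $B$. Let $b,\psi$ be as in Lemma 5, and suppose that $\tilde u$ is thin at some level $b'<b$. Then there are $\kappa\in(0,1)$ and $C'$ such that*
$$\psi\big(\chi(t,u(x,t))\big)\le C'\big(e^{t\Delta}w_0(x)\big)^{\kappa/2}\qquad(x\in\mathbb R^N,\ t\ge2). \tag{10}$$
*In particular, $u$ goes extinct.*

*Proof.* **Step 1: linearization.** For $0\le\lambda\le1$, let $u^\lambda$ be the solution with datum $u_0+\lambda w_0$. All these solutions are thin at level $b'$, with a common radius. For $\mu\le\lambda$,
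$$0\le u^\lambda-u^\mu\le(\lambda-\mu)e^{Lt}.$$

By Fubini's theorem and the Lipschitz chain rule, for almost every $\lambda$ the derivative $w^\lambda=\partial_\lambda u^\lambda$ exists at almost every $(x,t)$, and $\partial_\lambda f(t,u^\lambda)=f_u(t,u^\lambda)w^\lambda$ there. For such $\lambda$, dominated convergence in Duhamel's formula shows that $w^\lambda$ exists at every $(x,t)$ with $t>0$ and solves
$$w_t=\Delta w+f_u(t,u^\lambda)w,\qquad w(\cdot,0)=w_0 .$$
With $H=e^{t\Delta}w_0>0$, we obtain
$$w^\lambda\ge e^{-Lt}H,\qquad \int_0^1w^\lambda\,d\lambda=\tilde u-u\le1. \tag{11}$$

In Steps 2–4, fix such a $\lambda>0$ and write $u,v,w$ for $u^\lambda,\chi(t,u^\lambda),w^\lambda$. Note that $v>0$ for $t>0$. **All constants are independent of $\lambda$.**

Put $r=\log\rho$ and $A=1+\sup(|r_{uu}|+2r_u^2)$. For $\kappa\in(0,1)$, to be chosen, define on $t\ge1$
$$q=\kappa A\,(m_++|\nabla u|^2),\qquad \mathcal L=\partial_t-\Delta-f_u(t,u)+q .$$
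The potential of $\mathcal L$ is bounded independently of $\kappa$.

**Step 2: a subsolution.** For $s\ge1$, let $\Lambda^s$ solve
$$\mathcal L\Lambda^s=q|\nabla u|\quad(t>s),\qquad \Lambda^s(\cdot,s)=|\nabla u(\cdot,s)| .$$
For a unit vector $e$, differentiating (1) gives $\mathcal L\partial_eu=q\,\partial_eu$. So $\Lambda^s-\partial_eu$ is a supersolution of $\mathcal L$ with nonnegative initial value. By comparison,
$$(\Lambda^s-\partial_eu)(\cdot,s+1)\ge e^{-C}e^{\Delta}\big(|\nabla u(\cdot,s)|-\partial_eu(\cdot,s)\big)\ge0 .$$
At each $x$, choose $e$ with $\partial_eu(x,s+1)=|\nabla u(x,s+1)|$. Lemma 6 gives $c_0>0$, independent of $\kappa$, such that
$$\Lambda^{t-1}(x,t)\ge|\nabla u(x,t)|+c_0\mathbf 1_{\{v(x,t)\ge b\}}\qquad(t\ge2). \tag{12}$$

For $t\ge2$, define the bounded, continuous, nonnegative function
$$\Lambda(x,t)=\int_{t-1}^t\Lambda^s(x,t)\,ds .$$
Leibniz's rule and (12) give
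$$\mathcal L\Lambda=q|\nabla u|+|\nabla u|-\Lambda^{t-1}(\cdot,t)\le q|\nabla u|-c_0\mathbf 1_{\{v\ge b\}} .$$
To justify the equality in distributions, test the equation for $\Lambda^s$ on $s<t<s+1$ and integrate in $s$.

Let $Z=\Lambda+\varepsilon\Psi(t,u)$ with $0<\varepsilon\le1$, and write $\xi=|\nabla u|$. By (6),
$$\mathcal LZ\le\kappa A\,(m_++\xi^2)(\xi+\Psi_+)-\varepsilon E-c_0\mathbf 1_{\{v\ge b\}} . \tag{13}$$
On $\{v\ge b\}$, the function $E$ is bounded. Fix $\varepsilon$ so that $\varepsilon|E|\le c_0/2$ there.

Next fix $\kappa$ so small that the first term on the right of (13) is at most $c_0/2$ everywhere, and at most $\varepsilon E$ on $\{v<b\}$. The latter is possible by (8). Then
$$\mathcal LZ\le0\qquad(t>2).$$

**Step 3: a supersolution.** Let
$$W=w^{1-\kappa}\rho^{\kappa}H^{\kappa/2},\qquad \ell=\log W .$$
By (4), (5), and the equations for $w$ and $H$,
$$(\partial_t-\Delta)\ell=f_u-\kappa m-\kappa r_{uu}|\nabla u|^2+(1-\kappa)|\nabla\log w|^2+\tfrac\kappa2|\nabla\log H|^2 .$$
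The vector $\nabla\ell$ is the convex combination of $\nabla\log w$, $2r_u\nabla u$ and $\nabla\log H$ with weights $1-\kappa$, $\kappa/2$ and $\kappa/2$. Hence
$$|\nabla\ell|^2\le(1-\kappa)|\nabla\log w|^2+2\kappa r_u^2|\nabla u|^2+\tfrac\kappa2|\nabla\log H|^2 .$$
Subtracting gives
$$\frac{(\partial_t-\Delta)W}{W}\ge f_u-\kappa m-\kappa(r_{uu}+2r_u^2)|\nabla u|^2\ge f_u-q .$$
Thus $\mathcal LW\ge0$.

**Step 4: ordering at time $2$.** We show that
$$Z(\cdot,2)\le CH(\cdot,2)^{1-\kappa/2}. \tag{14}$$
By (11), this implies $Z(\cdot,2)\le CW(\cdot,2)$ with a larger $C$.

Put $\gamma=\sqrt{1-\kappa/2}$ and $\Gamma(t)=e^{t\Delta}\tilde u_0$. Hölder's inequality against the heat kernel gives
$$|\nabla e^{\tau\Delta}\phi|\le C\tau^{-1/2}\big(e^{\tau\Delta}|\phi|\big)^\gamma\qquad\text{if }|\phi|\le1 .$$
For $t\le2$, we have $u\le e^{2L}\Gamma$ and $|f(t,u)|\le Lu$. Duhamel's formula therefore gives $|\nabla u(\cdot,t)|\le C\Gamma(t)^\gamma$ for $1\le t\le2$.

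By Jensen's inequality, $e^{\tau\Delta}(\Gamma(s)^\gamma)\le\Gamma(s+\tau)^\gamma$. Applying this in the equation for $\Lambda^s$, $1\le s\le2$, yields
$$\Lambda(\cdot,2)\le C\Gamma(2)^\gamma .$$

Suppose that $\theta>0$. Then $\psi(0)<0$, while $\Gamma(2)$ vanishes at infinity. So $Z(\cdot,2)$ is negative outside a ball independent of $\lambda$. Inside that ball, $Z$ is bounded and $H(\cdot,2)$ has a positive minimum. This proves (14).

Suppose that $\theta=0$. Then $\Psi\le Cu$, so $Z(\cdot,2)\le C\Gamma(2)^\gamma$. The Gaussian bounds
$$H(x,2)\ge c\,e^{-|x|^2/8-C|x|},\qquad e^{2\Delta}\mathbf 1_B(x)\le Ce^{-|x|^2/8+C|x|}$$
give $e^{2\Delta}\mathbf 1_B\le CH(\cdot,2)^\gamma$. Since $\tilde u_0\le Cw_0+\mathbf 1_B$ and $H\le1$, we get $\Gamma(2)\le CH(\cdot,2)^\gamma$. This proves (14), because $\gamma^2=1-\kappa/2$.

**Step 5: conclusion.** By comparison, $Z\le CW$ for all $t\ge2$. We now restore the superscript $\lambda$. Since $\Lambda\ge0$ and $\psi$ is increasing, for almost every $\lambda$,
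$$\psi(\chi(t,u))\le\psi(\chi(t,u^\lambda))\le C(w^\lambda)^{1-\kappa}H^{\kappa/2}.$$
By (11) and Jensen's inequality, $\int_0^1(w^\lambda)^{1-\kappa}d\lambda\le1$. Integrating in $\lambda$ proves (10).

Since $w_0\in X$, the right side of (10) tends to $0$ uniformly. If $\theta=0$, this gives extinction. If $\theta>0$, it gives
$$\limsup_{n\to\infty}\|u(\cdot,n)\|_\infty\le a_0<\theta,$$
and Lemma 4(1) gives extinction. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

Suppose that $\tilde u$ does not propagate. Choose a ball $B$ on which the two data differ. If $\theta=0$, take $B$ so large that (2) holds outside it. If $\theta>0$, put $\eta=1$. Replace $\tilde u_0$ by
$$\min\{\tilde u_0,\ (1+\eta)u_0+\mathbf 1_B\}. \tag{15}$$
The new datum lies in $X$, dominates $u_0$, differs from $u_0$, and does not lead to propagation. If $\theta=0$, then $w_0=\eta u_0$ outside $B$, so $\tilde u_0\le(1+1/\eta)w_0+\mathbf 1_B$.

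Take $b>\theta$ from Lemma 5. By Lemma 4(3), $\tilde u$ is thin at any level $b'\in(\theta,b)$. Proposition 7 shows that $u$ goes extinct. ∎

### Proof of Theorem 2

Suppose that $\tilde u$ does not propagate. After the replacement (15), $\tilde u_0$ has compact support. By Lemma 4, $\tilde u$ is thin at every level above $\theta$.

Let $\bar u$ be the solution with datum $(u_0+\tilde u_0)/2$. It suffices to show that $\bar u$ is thin at some level $b'<\theta$. Proposition 7, applied to $u$ and $\bar u$ with $b=\theta$, then gives extinction of $u$.

*First, $\sup_{t\ge1}\|\tilde u(\cdot,t)\|_\infty<1$.* We have
$$1-\tilde u(\cdot,t)\ge e^{-L(t-s)}e^{(t-s)\Delta}\big(1-\tilde u(\cdot,s)\big).$$
For $1\le t\le2$, take $s=0$ and use the compact support. For $t\ge2$, take $s=t-1$. By thinness at level $(1+\theta)/2$ and the gradient bound, every point is within a fixed distance of a ball of fixed radius on which $1-\tilde u(\cdot,s)\ge(1-\theta)/4$. In both cases the right side is bounded below by a positive constant.

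*Second, there are $\tau>0$ and $\mu>1$ such that*
$$\tilde u(x,1+\tau)>\bar u(x/\mu,1)\qquad\text{for all }x. \tag{16}$$
For $t\le2$, the source $f(\tilde u)\ge0$ is supported in a fixed ball. The heat kernel increases in time where $|x|^2>2Nt$. So Duhamel's formula gives $\tilde u(x,1+\tau)\ge\tilde u(x,1)$ for all $\tau\in[0,1]$ and all $x$ outside a fixed ball. Since $\tilde u(\cdot,1)>\bar u(\cdot,1)$ everywhere, (16) holds with $\mu=1$ for some small $\tau>0$.

Fix this $\tau$. The bounds
$$\tilde u(x,1+\tau)\ge c\,e^{-|x|^2/(4+4\tau)-C|x|},\qquad \bar u(x/\mu,1)\le Ce^{-|x|^2/(4\mu^2)+C|x|}$$
give (16) outside a fixed ball whenever $1\le\mu^2\le1+\tau/2$. Inside that ball, (16) holds for $\mu$ near $1$ by continuity.

*Finally, we rescale as in [Zl].* Extend $f$ by $0$ to negative arguments. For small $\sigma>0$, put
$$U(x,t)=\bar u(x/\mu,\,1+t/\mu^2),\qquad Y=U+\sigma(U-\theta/2).$$
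If $\sigma$ is small enough, then $Y<1$, $1+\sigma\le\mu^2$, and
$$Y_t-\Delta Y=(1+\sigma)\mu^{-2}f(U)\le f(Y).$$
The last inequality is checked in three ranges.

* If $U\le\theta$, then $f(U)=0\le f(Y)$.
* If $\theta<U\le\theta+\delta/2$, then $U\le Y\le\theta+\delta$, so $f(U)\le f(Y)$.
* If $U\ge\theta+\delta/2$, then $f(U)\ge c>0$ because $\sup U<1$. Also $f(Y)\ge f(U)-L\sigma$. Since $\mu>1$ is fixed, the inequality holds for small $\sigma$.

The set $\{U(\cdot,0)\ge\theta/2\}$ is compact, and $Y(\cdot,0)\le U(\cdot,0)$ outside it. So (16) gives $Y(\cdot,0)\le\tilde u(\cdot,1+\tau)$ for small $\sigma$. By comparison,
$$Y(\cdot,t)\le\tilde u(\cdot,1+\tau+t)\qquad(t\ge0).$$

Choose $b'<\theta$ with $b'':=b'+\sigma(b'-\theta/2)>\theta$. A ball on which $\bar u\ge b'$ at some time $t\ge1$ yields a larger ball on which $\tilde u\ge b''$ at a later time. Since $\tilde u$ is thin at level $b''$, the solution $\bar u$ is thin at level $b'$. ∎

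### Proof of Corollary 3

Let $u_\lambda$ be the solution with datum $\phi_\lambda$. For each integer $n\ge1$, the map $\lambda\mapsto u_\lambda(\cdot,n)$ is continuous in $L^\infty$, because
$$|u_\lambda-u_\mu|\le e^{Lt}e^{t\Delta}|\phi_\lambda-\phi_\mu|.$$

By (I), propagation is equivalent to having $u_\lambda(\cdot,n)>a_*$ on $\overline{B_{R_*}}$ for some such $n$. Hence the propagating parameters form a relatively open interval $(\lambda^*,1]$. For $\lambda<\lambda^*$, apply Theorem 1 or 2 to the pair $\phi_\lambda,\phi_{\lambda^*}$. Since $u_{\lambda^*}$ does not propagate, $u_\lambda$ goes extinct.

If $\theta>0$, Lemma 4(1) shows that extinction is equivalent to $\|u_\lambda(\cdot,n)\|_\infty<\theta$ for some $n$. This condition is open in $\lambda$, so extinction does not occur at $\lambda^*$. In particular, $\lambda^*>0$. ∎
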